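\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathbb T}
\newcommand{\tu}{\tilde u}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Quasi-neutral inviscid limit of the NSP system]{The quasi-neutral inviscid limit of the Navier--Stokes--Poisson system beyond shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional Navier--Stokes--Poisson system for warm or cold ions with Boltzmann electrons, as the viscosity $\nu$ and the Debye length $\varepsilon$ vanish together. For periodic data of arbitrary size and $\varepsilon\le\nu^{1+\delta}$, with any $\delta>0$, we prove that a subsequence of the solutions converges strongly, globally in time, to a bounded entropy solution of the quasi-neutral Euler system. The limit may contain vacuum and shocks of any strength. The condition on $\varepsilon$ covers every power law for which the Debye length is small compared with the width of a viscous shock layer. The proof uses a family of entropies with memory, built from a half-order average of the velocity along particle paths. Their dissipation has a sign by a Hardy inequality, and after a correction it absorbs the dispersive effect of the Poisson coupling.
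\end{abstract}
\maketitle

\section{Introduction}

We consider the Navier--Stokes--Poisson (NSP) system for ions on $\T=\mathbb R/\mathbb Z$:
\begin{equation}\label{NSP0}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+T\rho)_x=\nu u_{xx}-\rho\phi_x,\qquad -\varepsilon^2\phi_{xx}=\rho-e^\phi .
\end{equation}
The unknowns are the ion density $\rho$, the velocity $u$ and the electric potential $\phi$. The parameters are the ion temperature $T\ge0$, the viscosity $\nu>0$ and the Debye length $\varepsilon>0$. Setting $\nu=\varepsilon=0$ formally gives the quasi-neutral Euler system, with $\phi=\ln\rho$ and pressure $(T+1)\rho$.

Weak shock profiles of the NSP system were constructed in \cite{DLZ}, and their stability was studied in \cite{DLZ,KKS,Sh}. These profiles resolve shocks of the quasi-neutral Euler system, and in \cite{Sh} the stability of the limiting shock appears as a factor in the derivative of the Evans function. That theory concerns one weak wave at fixed $\nu$ and $\varepsilon$. It leaves open whether the quasi-neutral Euler system describes general solutions of \eqref{NSP0} once shocks have formed. In this paper we show that it does, for large data and for all times, when $\varepsilon/\nu$ tends to zero at any algebraic rate.

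\subsection{The limit system}
We divide $u$ and $\nu$ by $\sqrt{T+1}$, multiply $t$ by the same number, and put $\vartheta=1/(T+1)\in(0,1]$. Then \eqref{NSP0} becomes
\begin{equation}\label{NSP}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+\big(\rho u^2+(1-\vartheta)\rho\big)_x=\nu u_{xx}-\vartheta\rho\phi_x,\qquad -\varepsilon^2\phi_{xx}=\rho-e^\phi,
\end{equation}
and the limit system is
\begin{equation}\label{Euler}
\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+(\rho u^2+\rho)_x=0 .
\end{equation}
For $c\in(-1,1)$ we set
\begin{equation}\label{par}
\alpha=\frac1{1-c^2},\qquad\beta=c\alpha,\qquad a=\alpha-1=c\beta .
\end{equation}
System \eqref{Euler} has the convex entropies and fluxes
\begin{equation}\label{etaq}
\eta_c=\rho^\alpha e^{\beta u},\qquad q_c=(u+c)\eta_c ,
\end{equation}
both understood to be zero where $\rho=0$.

\begin{definition}
A \emph{bounded entropy solution} with data $(\rho_0,u_0)$ is a weak solution of the Cauchy problem for \eqref{Euler} such that $\rho\ge0$, $\rho e^{|u|}\in L^\infty$, and
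\begin{equation}\label{entineq}
\iint(\eta_c\psi_t+q_c\psi_x)\,dx\,dt+\int\eta_c(\rho_0,u_0)\psi(0,x)\,dx\ge0
\end{equation}
for all $c\in(-1,1)$ and all nonnegative $\psi\in C_c^1([0,\infty)\times\T)$.
\end{definition}

The usual energy inequality follows from \eqref{entineq}, because $(\eta_c+\eta_{-c}-2\rho)/(2c^2)\to\frac12\rho u^2+\rho\ln\rho$ as $c\to0$.

\subsection{Main result}
Fix $K_0>0$ and $\delta\in(0,\frac14]$, and write $L=\ln(1/\nu)$. Let $(\rho_0,u_0)$ be measurable, with $\rho_0\ge0$ and $\rho_0e^{|u_0|}\le K_0$. For \eqref{NSP} we take smooth data such that $(\rho_0^\nu,\rho_0^\nu u_0^\nu)\to(\rho_0,\rho_0u_0)$ a.e. and
\begin{equation}\label{data}
\rho_0^\nu e^{|u_0^\nu|}\le K_0,\qquad\rho_0^\nu\ge 1/L,\qquad\|(\nu\partial_x)^j(\rho_0^\nu,u_0^\nu)\|_{L^\infty}\le C_j\nu^\delta\quad(j\ge1).
\end{equation}
Smooth positive data independent of $\nu$ satisfy \eqref{data} for small $\nu$. In general the set $\{\rho e^{|u|}\le K_0\}$ is convex in $(\rho,\rho u)$. So it suffices to mollify $(\rho_0,\rho_0u_0)$ at scale $\sqrt\nu$ and take a convex combination with $(K_0,0)$, the latter with weight $1/(K_0L)$.

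\begin{theorem}\label{Main}
Let $T\ge0$. Assume \eqref{data} and
\begin{equation}\label{regime}
0<\varepsilon\le K_0\,\nu^{1+\delta}.
\end{equation}
For every $t_*>0$ and all sufficiently small $\nu$, system \eqref{NSP} has a smooth solution $(\rho^\nu,u^\nu,\phi^\nu)$ on $[0,t_*]\times\T$, and the following statements hold.
\begin{enumerate}[(i)]
\item For every $\omega>0$ there is a constant $C$ independent of $\nu$ and $\varepsilon$ such that, on $[0,t_*]\times\T$,
\[
\rho^\nu+|u^\nu|\le C\nu^{-\omega},\qquad|e^{\phi^\nu}-\rho^\nu|\le C\nu^{-\omega}\varepsilon^2/\nu^2 .
\]
\item Every sequence $\nu\to0$ has a subsequence along which
\[
\big(\rho^\nu,\ \rho^\nu u^\nu,\ \rho^\nu(u^\nu)^2,\ e^{\phi^\nu}\big)\to(\rho,\ \rho u,\ \rho u^2,\ \rho)
\]
in $L^r_{\rm loc}([0,\infty)\times\T)$ for all $r<\infty$. The limit is a bounded entropy solution of \eqref{Euler} with data $(\rho_0,u_0)$, and $\rho e^{|u|}\le K_0$ a.e.
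\end{enumerate}
\end{theorem}

\begin{remark}
A viscous shock layer has width of order $\nu$. Inside it, the electric force differs from the gradient of the electron pressure $\rho$ by a term of order $\varepsilon^2/\nu^3$. This is unbounded in the range \eqref{regime}, so the Poisson coupling cannot be treated as a small external force. The theorem also includes cold ions, $T=0$. In that case \eqref{NSP0} has no pressure term, and the whole pressure in \eqref{Euler} is produced by the field.
\end{remark}

\begin{remark}
We do not reach the ratio $\varepsilon\sim\nu$, at which dispersion enters the shock layer at leading order. We treat periodic solutions only. We also do not prove uniqueness of the limit, which is why a subsequence is needed.
\end{remark}

\subsection{Relation to previous work}
The quasi-neutral limit for ions was justified for smooth solutions by Cordier and Grenier \cite{CG}, and for cold ions by Pu and Guo \cite{PG}. These arguments stop when the Euler solution loses regularity. The theory of NSP shocks in \cite{DLZ,KKS,Sh}, and its recent extension to heat-conducting ions \cite{DL,LY}, deals with weak shocks at fixed parameters. We know of no published result on the joint limit for \eqref{NSP0} with large data past the formation of shocks.

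Without an electric field, Chen and Perepelitsa \cite{CP} proved the inviscid limit for the pressures $\rho^\gamma$ with $\gamma>1$. Germain and LeFloch \cite{GL} added capillarity, and Schrecker and Schulz \cite{SS} allowed pressures that are linear at large density. These works use entropies whose production is controlled by the energy dissipation. The Boltzmann relation makes the limiting pressure linear down to vacuum, and then the production of the entropies \eqref{etaq} carries the unbounded weight $\rho^ae^{\beta u}$. For \eqref{Euler}, Huang and Wang \cite{HW} and LeFloch and Shelukhin \cite{LS} obtained compactness with artificial viscosity. For physical viscosity and linear pressure, Eo, Eun, Kang and Oh \cite{EEKO} proved stability of weak Riemann shocks among inviscid limits.

We borrow several ideas. The effective velocity $h$ below goes back to Kanel' \cite{Ka}, and the compactness framework is that of Murat and Tartar \cite{Ta}. The analytic continuation of the entropies \eqref{etaq} in their parameter comes from \cite{HW}. The four-point identity in Lemma~\ref{reduce} is akin to the cyclic identity in \cite{CL}.

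\subsection{Main ideas of the proof}
Take $\nu$ as the unit of length and time, and use the mass coordinate $y$. At $\varepsilon=0$, the linearized system has the symbol $\partial_y^2-\lambda^2/(1+\lambda)$, where $\lambda$ is dual to time. It factors as
\[
\Big(\partial_y-\frac{\lambda}{\sqrt{1+\lambda}}\Big)\Big(\partial_y+\frac{\lambda}{\sqrt{1+\lambda}}\Big).
\]
This suggests replacing $u$ in \eqref{etaq} by $\tu=(1+\partial_\tau)^{-1/2}u$, where $d\tau=\rho\,dt$ along each particle path. In the nonlinear problem this averaging does not commute with $\partial_y$. The commutator is, however, a quadratic form in the history of $(\ln\rho)_y$, and a Hardy inequality shows that it has the favorable sign. We obtain a dissipative balance law for every $c\in(-1,1)$.

The Poisson coupling adds to this law a term that is linear in $\sigma=\phi-\ln\rho$. We remove it by correcting the entropy and its flux. The remaining terms are quadratic and contain the small factor $\varepsilon^2/\nu^2$, at the price of additional derivatives. Weighted energy estimates and interpolation show that each derivative costs only an arbitrarily small power of $\nu$, so \eqref{regime} suffices. Taking $|c|$ close to $1$ gives the pointwise bounds that these estimates require.

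\medskip
\emph{Plan of the paper.} Section~\ref{sec:ref} sets up the a priori assumption. Section~\ref{sec:ent} derives the balance law, and Section~\ref{sec:est} estimates the Poisson terms and closes the assumption. Section~\ref{sec:comp} proves Theorem~\ref{Main}. The higher-order estimates are proved in Appendix~\ref{app}.

\section{Reformulation on the viscous scale}\label{sec:ref}

We drop the superscript $\nu$. Define $y$ by $\nu\,dy=\rho\,dx-\rho u\,dt$, and replace $t$ by $t/\nu$ without changing its name. Then $y$ runs over a circle whose length lies in $[1,K_0/\nu]$, and $0\le t\le t_*/\nu$. These variables are used everywhere except in Section~\ref{sec:comp}. A subscript $0$ denotes an initial value. Put
\[
R=\ln\rho,\qquad w=-R_y,\qquad h=u-w,\qquad\sigma=\phi-R,\qquad\kappa=\varepsilon^2/\nu^2\le C\nu^{2\delta}.
\]
System \eqref{NSP} gives
\begin{gather}
R_t=-\rho u_y,\qquad u_t=(\rho u_y)_y+\rho(w-\vartheta\sigma_y),\qquad h_t=\rho(w-\vartheta\sigma_y),\label{sys}\\
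e^\sigma-1=\kappa(\rho\phi_y)_y=\kappa\rho\,(\sigma_{yy}-w\sigma_y+w^2-w_y),\qquad\phi_y=\sigma_y-w.\label{poi}
\end{gather}
For fixed $\nu$ and $\varepsilon$, the standard iteration gives a unique local smooth solution. It continues as long as $\rho^{\pm1}$ and the $H^3$ norm of $(R,u)$ remain bounded.

Let $\gamma\in(0,\delta/2)$ be small. We assume that on an interval $[0,t_1]\subset[0,t_*/\nu]$,
\begin{equation}\label{boot}
\rho+|u|+|w|\le\nu^{-\gamma},\qquad|u_y|\le\nu^{-\delta/2},\qquad|\sigma|+|\sigma_y|\le\nu^\delta .
\end{equation}

\emph{Notation.} We write $F_1\lesssim F_2$ if for every $\omega>0$ there is $\gamma_\omega>0$ such that $F_1\le C\nu^{-\omega}F_2$ whenever $\gamma\le\gamma_\omega$ and $\nu$ is small. The constant $C$ and the range of $\nu$ may depend on $\omega$, $\gamma$, and the parameters $c$ and $p$ used below, but not on $t_1$ or $\varepsilon$. The threshold $\gamma_\omega$ may depend on the number of derivatives involved, but \emph{not on $c$ or $p$}. For example, $\rho\lesssim1$ and $L^n\lesssim1$ for every $n$.

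By \eqref{data},
\begin{equation}\label{init}
|u_0|\le CL,\qquad|\partial_y^j(R_0,u_0)|\lesssim\nu^\delta\quad(j\ge1).
\end{equation}
Apply the maximum principle to the Poisson equation in \eqref{NSP} and to its first three derivatives. This gives $\min\rho_0\le e^{\phi_0}\le\max\rho_0$ and $|(\nu\partial_x)^j\phi_0|\lesssim1$ for $j\le3$. Since $e^\sigma-1=\varepsilon^2\phi_{xx}/\rho$, we get $|\sigma_0|+|\sigma_{0,y}|\lesssim\kappa$. Thus \eqref{boot} holds strictly at $t=0$ for small $\nu$.

\begin{proposition}\label{der}
Under \eqref{boot}, for every $j\ge0$,
\[
|\partial_y^ju|+|\partial_y^jw|\lesssim1,\qquad|\partial_y^j\sigma|\lesssim\kappa .
\]
\end{proposition}

The proof is given in Appendix~\ref{app}.

\section{Entropies with memory}\label{sec:ent}

In this section we derive an exact balance law for smooth solutions. No smallness is used.

\subsection{Averages along particle paths}
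Let $\tau(t,y)=\int_0^t\rho(t',y)\,dt'$ and $\partial_\tau=\rho^{-1}\partial_t$. The derivative $\partial_y$ is always taken at fixed $t$. For a function $F$ and $s\ge0$, let $F^s(t,y)$ be the value of $F$ at the same $y$ and at the earlier time when $\tau$ was smaller by $s$. If $s>\tau$, we put $F^s=F_0$. We write $F_y^s$ for $(F_y)^s$. With
\[
k(s)=\frac{e^{-s}}{\sqrt{\pi s}},\qquad\int_0^\infty k\,ds=1,\qquad k*k=e^{-s},\qquad-k'=\Big(1+\frac1{2s}\Big)k\ge k,
\]
we define
\[
\J F=\int_0^\infty k(s)F^s\,ds,\qquad\B F=\partial_\tau\J F=\int_0^\tau k(s)F_\tau^s\,ds=\int_0^\infty(-k'(s))(F-F^s)\,ds .
\]
Set
\[
\tu=\J u,\qquad\tilde h=\J\tu=\int_0^\infty e^{-s}u^s\,ds,\qquad\text{so that}\quad\B\tu=\tilde h_\tau=u-\tilde h .
\]
Since $\tau_y=-\int_0^t\rho w\,dt'$, the function
\[
B(s):=\tau_y-\tau_y^s=-\int_0^{\min(s,\tau)}w^{s'}\,ds'
\]
measures how the clocks of neighboring particles drift apart. Differentiating the relation that defines $F^s$, we find $\partial_y(F^s)=F_y^s+B(s)F_\tau^s$ for $s<\tau$. Hence
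\begin{equation}\label{comm}
\tu_y=\J u_y+\int_0^\tau kB\,u_\tau^s\,ds .
\end{equation}
Finally, let
\[
W=\int_0^\tau k\,(w^s)^2\,ds=\int_0^\infty k\,(B')^2\,ds,\qquad Q=W-\frac12\int_0^\infty(k'+k'')B^2\,ds .
\]

\begin{lemma}\label{hardy}
We have $\int_0^\infty k\,(s^{-1}+s^{-2})B^2\,ds\le2W$ and $\frac14W\le Q\le W$.
\end{lemma}

\begin{proof}
Since $B=O(s)$ as $s\to0$, an integration by parts gives
\[
0\le\int_0^\infty k\Big(B'-\frac B{2s}\Big)^2ds=W-\int_0^\infty k\Big(\frac1{2s}+\frac1{2s^2}\Big)B^2\,ds .
\]
The second assertion follows from $\frac12(k'+k'')=k\big(\frac1{4s}+\frac3{8s^2}\big)\le\frac34k\big(\frac1{2s}+\frac1{2s^2}\big)$.
\end{proof}

\begin{lemma}\label{side}
The functions $R$ and $\tu$ satisfy
\begin{equation}\label{sideways}
R_y+\B\tu=r_1,\qquad\tu_y+\B R=-Q+r_2,
\end{equation}
where
\begin{align*}
r_1&=h-\tilde h=-w_0e^{-\tau}-\vartheta\int_0^\tau e^{-s}\sigma_y^s\,ds,\\
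r_2&=u_{0,y}\int_\tau^\infty k\,ds-w_0k(\tau)B(\tau)-\vartheta\int_0^\tau kB\,\sigma_y^s\,ds .
\end{align*}
\end{lemma}

\begin{proof}
We have $R_y+\B\tu=(h-u)+(u-\tilde h)=h-\tilde h$. By \eqref{sys}, this difference solves $(1+\partial_\tau)(h-\tilde h)=-\vartheta\sigma_y$ with initial value $-w_0$. This proves the first equation.

Since $u_y=-R_\tau$, we have $\J u_y=-\B R+u_{0,y}\int_\tau^\infty k$. Also $u_\tau=w_\tau+w-\vartheta\sigma_y$, so $u_\tau^s=B''-B'-\vartheta\sigma_y^s$ for $s<\tau$. Integrating by parts,
\[
\int_0^\tau kB(B''-B')\,ds=-W+\frac12\int_0^\tau(k'+k'')B^2\,ds+\Big[kBB'-\frac{k+k'}2B^2\Big]_0^\tau .
\]
The boundary terms at $0$ vanish. At $s=\tau$, the first boundary term equals $-w_0k(\tau)B(\tau)$. The second equals $\frac12\int_\tau^\infty(k'+k'')B^2\,ds$, because $B$ is constant for $s\ge\tau$. Thus the right-hand side is $-Q-w_0k(\tau)B(\tau)$, and \eqref{comm} gives the second equation.
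\end{proof}

\subsection{The corrected balance law}
Fix $0<|c|<1$, recall \eqref{par}, and put
\[
\zeta=aR+\beta\tu,\qquad G=e^\zeta,\qquad\Psi(z)=e^z-1-z,\qquad\Gamma=\int_0^\infty(-k'(s))\Psi(\zeta^s-\zeta)\,ds\ge0 .
\]
Thus $\rho G=\eta_c(\rho,\tu)$. For the correction we introduce
\[
S=\int_0^\tau e^{-s}\sigma^s\,ds,\qquad\K G=\int_0^\infty2e^{-2s}G^s\,ds,\qquad\lambda=\vartheta\alpha .
\]
These satisfy $S_\tau=\sigma-S$ and $(\K G)_\tau=2(G-\K G)$.

\begin{proposition}\label{law}
Let $\mathcal H=\J G+\lambda S(\J G-\K G)$ and $\mathcal F=c(1+\lambda S)\rho G$. Then
\begin{equation}\label{balance}
\mathcal H_t+\mathcal F_y+(1+\lambda S)\rho G(\Gamma+aQ)=\mathcal R,
\end{equation}
where
\[
\mathcal R=\rho G\big[\beta(r_1+\vartheta S_y)+ar_2+\lambda S(\beta r_1+ar_2)\big]+\lambda\rho\big[(\sigma-S)(\J G-\K G)-2S(G-\K G)\big].
\]
Moreover,
\begin{equation}\label{cancel}
r_1+\vartheta S_y=-w_0e^{-\tau}-\vartheta\int_0^\tau e^{-s}(B+w^s)\sigma^s\,ds .
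\end{equation}
\end{proposition}

\begin{proof}
By \eqref{par} and \eqref{sideways},
\[
(c\rho G)_y=\rho G(\beta R_y+a\tu_y)=\rho G(-\B\zeta-aQ+\beta r_1+ar_2).
\]
The last formula in the definition of $\B$ gives $G\B\zeta=\B G+G\Gamma$. Since $\rho\B G=(\J G)_t$, we obtain
\[
(\J G)_t+(c\rho G)_y+\rho G(\Gamma+aQ)=\rho G(\beta r_1+ar_2).
\]
We multiply this by $1+\lambda S$ and use $\lambda c=\vartheta\beta$ and
\[
S(\J G)_t=\big(S(\J G-\K G)\big)_t-\rho(\sigma-S)(\J G-\K G)+2\rho S(G-\K G).
\]
This proves \eqref{balance}. To get \eqref{cancel}, differentiate $S=\int_0^te^{\tau(t')-\tau(t)}(\rho\sigma)(t')\,dt'$ in $y$.
\end{proof}

\section{Uniform estimates}\label{sec:est}

We now assume \eqref{boot} and set
\[
\mathcal E(t)=\int\J G\,dy,\qquad\mathcal X=\sup_{[0,t_1]}\mathcal E+\iint\rho G(\Gamma+W)\,dy\,dt .
\]
Time integrals are taken over $[0,t_1]$. By \eqref{data}, $\mathcal E(0)\le C/\nu$. The main estimate of this section is the following.

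\begin{proposition}\label{entest}
There is $\gamma_1>0$, independent of $c$, such that for $\gamma\le\gamma_1$ and small $\nu$,
\[
\mathcal X\le C\nu^{-1},\qquad\iint|\mathcal R|\,dy\,dt\le C\nu^{\delta/2-1}.
\]
\end{proposition}

\subsection{Control of the Poisson terms}
By \eqref{sys} and Proposition~\ref{der}, we have $|R_\tau|+|u_\tau|\lesssim1$ and $|B(s)|\lesssim s$. With \eqref{comm}, this gives
\begin{equation}\label{lip}
|\zeta_\tau|+|\zeta_y|\lesssim1 .
\end{equation}
Hence $G$ varies by a bounded factor on $\tau$-intervals of length $s_0:=(1+\sup|\zeta_\tau|)^{-1}$, where $s_0^{-1}\lesssim1$. In particular,
\begin{equation}\label{GJG}
G\lesssim\J G,\qquad\nu^{10}\iint\rho G\,dy\,dt\lesssim\nu^9\mathcal X .
\end{equation}
The elementary inequalities $1\le C(e^z+\Psi(z))$ and $|e^z-1|\le C(\Psi(z)^{1/2}+\Psi(z))$, together with $2e^{-2s}\le Ck\le C(-k')$, yield
\begin{equation}\label{elem}
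G\le C\big(G^s+G\Psi(\zeta^s-\zeta)\big),\qquad|\J G-G|+|\K G-G|\le CG(\Gamma^{1/2}+\Gamma).
\end{equation}
We measure the departure from neutrality by
\[
Z^2=\sigma^2+\int_0^\tau(1+s)^2k(s)\big((\sigma^s)^2+(\sigma_y^s)^2\big)\,ds .
\]

\begin{lemma}\label{Zlemma}
We have $\iint\rho Gw^2\,dy\,dt\lesssim\mathcal X$ and $\iint\rho GZ^2\,dy\,dt\lesssim\nu^{4\delta}\mathcal X$.
\end{lemma}

\begin{proof}
Fix $y$ and use $\tau\in[0,\tau_1]$ as the time variable, where $\tau_1=\tau(t_1,y)$. By Fubini's theorem,
\[
\int_0^{\tau_1}GW\,d\tau=\int_0^{\tau_1}w(\tau)^2\int_0^{\tau_1-\tau}k(s)G(\tau+s)\,ds\,d\tau\ge\frac{s_0^{1/2}}C\int_0^{(\tau_1-s_0)_+}Gw^2\,d\tau .
\]
The integral of $Gw^2$ over the rest of $[0,\tau_1]$ is $\lesssim G(\tau_1)\lesssim\J G(\tau_1)$. Integration in $y$ proves the first bound.

Next fix $t$, and let $\|F\|_*^2=\int\rho GF^2\,dy$. If all $y$-derivatives of $F$ are $\lesssim1$, then
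\begin{equation}\label{interp}
\|F_y\|_*\lesssim\|F\|_*+\nu^5\|1\|_* .
\end{equation}
Indeed, Taylor's formula and the equivalence of norms on polynomials of degree $n$ give
\[
|F_y(y)|^2\le C_n\ell^{-3}\int_y^{y+\ell}F^2\,dy'+C_n\ell^{2n}\|\partial_y^{n+1}F\|_{L^\infty}^2 .
\]
Given $\omega$, take $\ell=\nu^{\omega}$ and $n\ge6/\omega$. Then take $\gamma$ so small that $|\partial_y^{n+1}F|\le C\nu^{-1}$ and $|(R+\zeta)_y|\le C/\ell$. The weight $\rho G$ now varies by a bounded factor on intervals of length $\ell$, and \eqref{interp} follows by integration.

From \eqref{poi} and \eqref{interp} we get $\|\sigma\|_*\lesssim\kappa(\|\sigma\|_*+\|w\|_*+\nu^5\|1\|_*)$. We absorb the first term on the right and use \eqref{interp} again:
\[
\|\sigma\|_*+\|\sigma_y\|_*\lesssim\kappa\|w\|_*+\nu^5\|1\|_* .
\]
By the first bound of the lemma and \eqref{GJG},
\begin{equation}\label{present}
\iint\rho G(\sigma^2+\sigma_y^2)\,dy\,dt\lesssim\nu^{4\delta}\mathcal X .
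\end{equation}

It remains to treat the history in $Z$. Let $F$ be $\sigma$ or $\sigma_y$, so that $|F|\lesssim\kappa$. We use the first inequality in \eqref{elem} for $s\le L^2$, and the decay of $k$ for $s>L^2$. This gives
\[
G\int_0^\tau(1+s)^2k\,(F^s)^2\,ds\lesssim\int_0^\tau k\,(GF^2)^s\,ds+\kappa^2G\Gamma+\nu^{10}G .
\]
Integrate with respect to $d\tau\,dy=\rho\,dt\,dy$. Since $\int k=1$, the first term on the right is controlled by \eqref{present}. The other two are $\lesssim\nu^{4\delta}\mathcal X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{entest}]
Since $e^{-s}\le C\sqrt s\,k(s)$, the Cauchy--Schwarz inequality and Lemma~\ref{hardy} give
\[
|S|+\int_0^\tau e^{-s}|\sigma_y^s|\,ds\le CZ,\qquad\int_0^\tau\big(e^{-s}|B+w^s||\sigma^s|+k|B||\sigma_y^s|\big)\,ds\le CW^{1/2}Z .
\]
We also have $|\sigma|+|S|\lesssim\kappa$. By \eqref{init}, the terms of $r_1$ and $r_2$ that contain $w_0$ or $u_{0,y}$ are $\lesssim\nu^\delta(1+\tau)k(\tau)$. Therefore \eqref{cancel} and \eqref{elem} yield
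\[
|\mathcal R|\lesssim\rho G\big((\Gamma+W)^{1/2}Z+Z^2+\kappa\Gamma+\nu^\delta(1+\tau)k(\tau)\big).
\]
For the last term, recall that $\zeta^s=\zeta_0$ for $s>\tau$. Thus $\Gamma\ge k(\tau)\Psi(\zeta_0-\zeta)$. Separating the cases $\tau\le L^2$ and $\tau>L^2$ and using \eqref{elem}, we find
\[
(1+\tau)k(\tau)G\lesssim G\Gamma+k(\tau)G_0+\nu^{10}G .
\]
Moreover, $\iint\rho k(\tau)G_0\,dy\,dt\le\mathcal E(0)$. With Lemma~\ref{Zlemma} and \eqref{GJG}, we conclude that $\iint|\mathcal R|\lesssim\nu^\delta\mathcal X$. So $\iint|\mathcal R|\le C\nu^{\delta/2}\mathcal X$ when $\gamma$ is below a threshold independent of $c$.

For small $\nu$ we have $1+\lambda S\ge\frac12$ and $\mathcal H\ge\frac12\J G$, because $\K G\le C\J G$. Also $Q\ge W/4$ and $\mathcal H=G_0$ at $t=0$. Integrating \eqref{balance}, we obtain $\mathcal X\le C\mathcal E(0)+C\nu^{\delta/2}\mathcal X$. This proves both estimates.
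\end{proof}

\subsection{Closing the a priori assumption}

\begin{proposition}\label{close}
For every sufficiently small $\gamma>0$ and all sufficiently small $\nu$, the solution exists on $[0,t_*/\nu]$ and satisfies \eqref{boot} and $\rho e^{|\tu|}\le\nu^{-\gamma}$.
\end{proposition}

\begin{proof}
We show that \eqref{boot} improves itself. Proposition~\ref{der} improves the bounds on $u_y$, $\sigma$ and $\sigma_y$ if $\gamma$ is small. We fix $\gamma$ small enough for this and for the estimates below, and only afterwards choose $c$ and $p$.

By Proposition~\ref{entest} and \eqref{GJG}, $\int G\,dy\lesssim\nu^{-1}$. Then \eqref{lip} gives $G\lesssim\nu^{-1}$, so $G\le C\nu^{-2}$. Apply this with $c$ and $-c$, where $c>0$. Since $a<\beta$, we get $(\rho e^{|\tu|})^a\le C\nu^{-2}$. Choosing $c$ so that $a\ge4/\gamma$, we obtain
\begin{equation}\label{sup}
\rho e^{|\tu|}\le C\nu^{-\gamma/2}.
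\end{equation}

To bound $u$, let $p\ge2$ be even. Multiplying the equation for $u$ in \eqref{sys} by $u^{p-1}$ gives
\[
\frac1p\frac d{dt}\int u^p\,dy+(p-1)\int\rho u^{p-2}u_y^2\,dy=I-\vartheta\int\rho u^{p-1}\sigma_y\,dy,\qquad I=\int\rho u^{p-1}w\,dy .
\]
Since $\rho w=-\rho_y$ and $w=u-h$, we have the two expressions
\[
I=(p-1)\int\rho u^{p-2}u_y\,dy=\int\rho(u^p-u^{p-1}h)\,dy .
\]
Write $I$ as twice the first expression minus the second, and use $2u_y\le u_y^2+1$ and $|\sigma_y|\le1$. Then
\[
\frac1p\frac d{dt}\int u^p\,dy\le\int\rho\big((p-1)u^{p-2}-u^p+|u|^{p-1}(|h|+1)\big)\,dy\le C\int\rho(1+h^p)\,dy .
\]
Now $h=\J\tu+r_1$ with $|r_1|\le1$. Jensen's inequality gives $\int(\J\tu)^p\,d\tau\le\int\tu^p\,d\tau+Cu_0^p$ along each particle path. By \eqref{sup}, $\rho\tu^p\le C\rho(L+|R|)^p\lesssim1$. Consequently $\int u^p\,dy\lesssim\nu^{-2}$, and so $\int u^p\,dy\le C\nu^{-3}$.

Since $|u_y|\le\nu^{-\delta/2}$, it follows that $\|u\|_{L^\infty}^{p+1}\le C\nu^{-4}$. For $p\ge8/\gamma$ we get $|u|\le C\nu^{-\gamma/2}$. The same bound holds for $w=u-\tilde h-r_1$, because $\tilde h$ is an average of $u$.

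Thus \eqref{boot} holds strictly for small $\nu$. The identity $(1/\rho)_t=u_y$ keeps $\rho$ away from zero, and Proposition~\ref{der} bounds the Sobolev norms. A continuation argument completes the proof.
\end{proof}

\section{Compactness and passage to the limit}\label{sec:comp}

We return to the original variables $(t,x)\in[0,t_*]\times\T$, so that
\begin{equation}\label{jac}
\rho^2\,dx\,dt=\nu^2\,d\tau\,dy .
\end{equation}
Proposition~\ref{close} holds for every small $\gamma$. From now on, therefore, $F_1\lesssim F_2$ means that $F_1\le C_\omega\nu^{-\omega}F_2$ for every $\omega>0$. In particular, $\rho+|u|+|\tu|+\rho e^{|\tu|}\lesssim1$. Since $e^\phi-\rho=\rho(e^\sigma-1)$, part (i) of Theorem~\ref{Main} follows from Propositions~\ref{der} and~\ref{close}.

Proposition~\ref{entest} and Lemma~\ref{Zlemma} now read
\begin{equation}\label{macro}
\sup_t\int\rho\J G\,dx\le C,\qquad\iint\rho^2G\Gamma\,dx\,dt\le C\nu,\qquad\iint\rho^2Gw^2\,dx\,dt\lesssim\nu .
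\end{equation}
The balance law \eqref{balance} becomes
\begin{equation}\label{eul}
(\rho\mathcal H)_t+(\rho u\mathcal H+\mathcal F)_x=-m^\nu+f^\nu,\qquad m^\nu\ge0,\quad\|m^\nu\|_{L^1}\le C,\quad\|f^\nu\|_{L^1}\le C\nu^{\delta/2}.
\end{equation}

\subsection{Removing the memory}

\begin{lemma}\label{remove}
For every $b\in(0,1)$ and $r<\infty$, the function $\rho e^{b|\tu|}$ is bounded in $L^r([0,t_*]\times\T)$. Moreover, $\|\rho(u-\tu)\|_{L^2}\le C\nu^\theta$ for some $\theta>0$. For each $0<|c|<1$,
\begin{equation}\label{closeL1}
\rho\mathcal H-\eta_c(\rho,\tu)\to0,\qquad\rho u\mathcal H+\mathcal F-q_c(\rho,\tu)\to0\qquad\text{in }L^1 .
\end{equation}
\end{lemma}

\begin{proof}
Averaging the first inequality in \eqref{elem} against $k$ gives $G\le C(\J G+G\Gamma)$. Using \eqref{macro} for $c$ and $-c$, with $c>0$, we find
\[
\iint\min(\rho,\rho^2)\,\rho^ae^{\beta|\tu|}\,dx\,dt\le C .
\]
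Choose $c$ so close to $1$ that $\alpha\ge r$ and $\beta\ge b(\alpha+1)$. The integrand then dominates $(\rho e^{b|\tu|})^\alpha$ where $\rho\ge1$, and $(\rho e^{b|\tu|})^{\alpha+1}$ where $\rho<1$. This proves the first assertion.

Let $g=\tilde h_\tau=u-\tilde h=w+r_1$, which vanishes at $t=0$. Then $u-u^s=g-g^s+\int_0^sg^{s'}ds'$. Minkowski's inequality in $L^2(d\tau\,dy)$ and \eqref{jac} give $\|\rho(u-\tu)\|_{L^2}\le C\|\rho g\|_{L^2}$. We know that $|r_1|\lesssim\nu^\delta$. Taking $a=1$ and both signs of $c$ in \eqref{macro} gives $\iint\rho^3w^2\lesssim\nu$. Since $|w|\lesssim1$, H\"older's inequality gives $\iint\rho^2w^2\lesssim\nu^{2/3}$. This proves the second assertion.

For the last one, note that $|\beta|-a=|c|/(1+|c|)<\frac12$. Therefore $G\lesssim\rho^{-1/2}$, and $\rho^2G+\rho^2G^3\lesssim1$. By \eqref{elem} and \eqref{macro}, $\iint\rho^2|\J G-G|\lesssim\nu^{1/2}$. On the other hand, Jensen's inequality gives $\int(\J G)^3d\tau\le\int G^3d\tau+CG_0^3$ along each path. So $\iint\rho^2|\J G-G|^3\lesssim1$, by \eqref{jac}. Interpolating between these two bounds, we obtain
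\[
\|\rho(\J G-G)\|_{L^2}\lesssim\nu^{1/8}.
\]
Since $|S|\lesssim\nu^{2\delta}$ and $\K G\le C\J G$, the first difference in \eqref{closeL1} is bounded in $L^1$ by a positive power of $\nu$. The second difference equals
\[
u(\rho\mathcal H-\rho G)+(u-\tu)\rho G+c\lambda S\rho G .
\]
It tends to zero in $L^1$, because $|u|\lesssim1$ and $|u-\tu|\rho G\lesssim(\rho|u-\tu|)^{1/2}$.
\end{proof}

\subsection{Reduction of the Young measure}
The pair $U=(\rho e^{\tu/2},\rho e^{-\tu/2})$ is bounded in every $L^r$ with $r<\infty$. Along a subsequence it generates a Young measure $\mu_{t,x}$ on $[0,\infty)^2$, which has finite moments of all orders for a.e.\ $(t,x)$. Brackets denote integration against this measure, and we write $u$ for the velocity variable on the state space.

If $|\operatorname{Re}b|<\frac12\operatorname{Re}s$, then $\rho^se^{bu}=U_1^{s/2+b}U_2^{s/2-b}$. This function and its products with powers of $u$ are continuous on the quadrant and grow polynomially. They vanish on its boundary, which represents the vacuum.

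We use the following div-curl lemma \cite{CDM}. Suppose that two sequences of vector fields converge weakly in $L^2$ on a bounded Lipschitz domain, and that their scalar products are equi-integrable. Suppose also that the divergences of the first and the curls of the second are precompact in the dual of $W_0^{1,\infty}$. Then the products converge in distributions to the product of the limits.

Bounded subsets of $L^1$ are precompact in that dual space. By \eqref{eul} and Lemma~\ref{remove}, the lemma applies to the pairs $(\eta_c,q_c)(\rho,\tu)$. Write $\eta_i=\eta_{c_i}$ and $q_i=q_{c_i}$. For a.e.\ $(t,x)$ we obtain
\begin{equation}\label{tartar}
(c_2-c_1)\av{\eta_1\eta_2}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1},\qquad c_1,c_2\in(-\tfrac12,\tfrac12),
\end{equation}
first for nonzero rational $c_i$, and then for all $c_i$ by continuity.

\begin{lemma}\label{reduce}
A probability measure on $[0,\infty)^2$ with finite moments of all orders that satisfies \eqref{tartar} is either supported in the vacuum or a Dirac mass.
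\end{lemma}

\begin{proof}
Assume that $\av\rho>0$, and let $N_{ij}=(c_j-c_i)\av{\eta_i\eta_j}$. By \eqref{tartar}, the $N_{ij}$ are the minors of a $2\times4$ matrix, so
\begin{equation}\label{plucker}
N_{12}N_{34}-N_{13}N_{24}+N_{14}N_{23}=0 .
\end{equation}
Let $\Omega$ be the connected component containing $0$ of the set
\[
\{c\in\mathbb C\setminus\{\pm1\}:|\operatorname{Re}\beta(c)|<\tfrac12\operatorname{Re}\alpha(c)\}.
\]
The left-hand side of \eqref{plucker} is holomorphic on $\Omega^4$, and hence vanishes there. On the segment $[-i,i]$ and on the unit circle minus $\{\pm1\}$, the number $\beta$ is imaginary and $\operatorname{Re}\alpha\ge\frac12$. So these sets lie in $\Omega$. For $c=(z+i)/(z-i)$ with $z>0$, we compute
\[
\eta_c=\rho^{1/2}\exp\Big(\frac i4\Big[z(u+R)+\frac{u-R}z\Big]\Big),\qquad\eta_{\bar c}=\overline{\eta_c}.
\]
Take $c_1,c_2$ of this form, with parameters $z_1,z_2$, and take $c_3=\bar c_1$, $c_4=\bar c_2$. Then \eqref{plucker} becomes
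\[
|c_1-\bar c_2|^2\big(\av\rho^2-|\av{\eta_1\bar\eta_2}|^2\big)=|c_1-c_2|^2\big(\av\rho^2-|\av{\eta_1\eta_2}|^2\big).
\]
Since $|c_1-c_2|/|c_1-\bar c_2|=|z_1-z_2|/(z_1+z_2)$, it follows that
\[
0\le\av\rho^2-|\av{\eta_1\bar\eta_2}|^2\le\Big(\frac{z_1-z_2}{z_1+z_2}\Big)^2\av\rho^2 .
\]
Let $z_2\to\infty$ with $z_1=z_2+4\xi$. Dominated convergence gives $|\av{\rho e^{i\xi(u+R)}}|=\av\rho$ for every real $\xi$. Hence $u+R$ is almost surely constant outside the vacuum. Letting $1/z_2\to\infty$ with $1/z_1=1/z_2+4\xi$ gives the same for $u-R$.

Outside the vacuum, the measure therefore consists of one atom, of some mass $m>0$. Now \eqref{tartar} gives $m=m^2$, so $m=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{Main}}
It remains to prove (ii). We restore the superscript $\nu$ and use a diagonal subsequence to cover all $t_*$.

By Lemma~\ref{reduce}, the functions $\rho^\nu$, $\rho^\nu\tu^\nu$ and $\rho^\nu(\tu^\nu)^2$ converge in every $L^r$, $r<\infty$. Their limits have the form $\rho$, $\rho u$ and $\rho u^2$. After a further extraction, $\rho^\nu\to\rho$ a.e., and $\tu^\nu\to u$ a.e.\ on $\{\rho>0\}$. By Lemma~\ref{remove} and the bound $\rho^\nu+|u^\nu|+|\tu^\nu|\lesssim1$, we may replace $\tu^\nu$ by $u^\nu$ in the three $L^r$ limits. By (i), $e^{\phi^\nu}\to\rho$ as well.

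The Poisson equation turns the momentum equation into
\[
(\rho^\nu u^\nu)_t+\big(\rho^\nu(u^\nu)^2+\rho^\nu\big)_x=\nu u^\nu_{xx}-\vartheta\Big(e^{\phi^\nu}-\rho^\nu-\frac{\varepsilon^2}2(\phi_x^\nu)^2\Big)_x .
\]
Here $\nu u^\nu\to0$ uniformly. The last bracket is $\lesssim\kappa$, by Proposition~\ref{der}. Thus $(\rho,u)$ is a weak solution of \eqref{Euler} with data $(\rho_0,u_0)$.

Given $0<|c|<1$, choose $b,\theta\in(0,1)$ with $b\theta>|c|$. Then
\[
\eta_c+|q_c|\le C(\rho e^{b|u|})^{\alpha\theta}\rho^{\alpha(1-\theta)}
\]
on the state space. With Lemma~\ref{remove}, this shows that $(\eta_c,q_c)(\rho^\nu,\tu^\nu)\to(\eta_c,q_c)(\rho,u)$ in $L^1$, including on the vacuum set. At $t=0$ we have $\rho^\nu\mathcal H=\eta_c(\rho_0^\nu,u_0^\nu)$, which converges in $L^1$ to $\eta_c(\rho_0,u_0)$ for the same reason. Passing to the limit in \eqref{eul} with the help of \eqref{closeL1}, we obtain \eqref{entineq}. The case $c=0$ is the conservation of mass.

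Finally, $\eta_c=(\rho e^{cu})^\alpha$, so \eqref{entineq} gives $\|\rho e^{cu}(t)\|_{L^\alpha(\T)}\le K_0$ for a.e.\ $t$. The same bound holds in $L^r(\T)$ for $r\le\alpha$. Letting $c\to\pm1$ and then $r\to\infty$, we conclude that $\rho e^{|u|}\le K_0$. \qed

\appendix
\section{Higher-order estimates}\label{app}

We prove Proposition~\ref{der}, in the variables of Section~\ref{sec:ref}. Write $\partial=\partial_y$, $\|g\|_\rho^2=\int\rho g^2\,dy$ and $V=\int\rho\,dy\lesssim\nu^{-1}$. For an integer $m\ge2$, set
\[
E_m=\|\partial^mu\|_{L^2}^2+\|\partial^mh\|_{L^2}^2,\qquad Y^2=V+\|\partial^{m+1}u\|_\rho^2+\|\partial^m\phi_y\|_\rho^2+\kappa^{-1}\|\partial^m\sigma\|_{L^2}^2 .
\]
The quantity $Y$ omits the damping due to the ion pressure, so the argument also covers $T=0$.

\emph{Step 1: weighted interpolation.} Divide the circle into intervals of length comparable to $\nu^\gamma$. By \eqref{boot}, $\rho$ varies by a bounded factor on each of them. If $|g|\lesssim1$, the Gagliardo--Nirenberg inequality on each interval gives
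\[
\int\rho|\partial^jg|^{2n/j}\,dy\lesssim V+\|\partial^ng\|_\rho^2\qquad(1\le j\le n).
\]
Suppose that $|g_i|\lesssim1$, that $\|\partial^{n_i}g_i\|_\rho\lesssim Y$, and that $\theta=\sum_ij_i/n_i\le1$. H\"older's inequality then yields
\begin{equation}\label{prod}
\Big\|\prod_i\partial^{j_i}g_i\Big\|_\rho\lesssim V^{(1-\theta)/2}Y^\theta .
\end{equation}

\emph{Step 2: the energy identity.} Let $g=h_t=\rho((1-\vartheta)w-\vartheta\phi_y)$. Since $h=u-w$, system \eqref{sys} gives
\[
\frac12E_m'=-\int\partial^{m+1}u\,\big(\partial^m(\rho u_y)+2\partial^{m-1}g\big)\,dy-\int\partial^mg\,\partial^mw\,dy .
\]
By \eqref{poi}, the last term equals
\[
-(1-\vartheta)\int\partial^m(\rho w)\,\partial^mw\,dy-\vartheta\int\partial^m(\rho\phi_y)\,\partial^m\phi_y\,dy-\frac\vartheta\kappa\int\partial^m(e^\sigma)\,\partial^m\sigma\,dy .
\]
We use Moser's inequality
\[
\|\partial^m(e^\sigma)-\partial^m\sigma\|_{L^2}\le C_m\|\sigma\|_{L^\infty}\|\partial^m\sigma\|_{L^2}\qquad(|\sigma|\le1),
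\]
whose constant is independent of the length of the circle, by scaling. It shows that the last integral is at least $\frac12\|\partial^m\sigma\|_{L^2}^2$ for small $\nu$. We expand the other derivatives using $\rho_y=-\rho w$ and $w=\sigma_y-\phi_y$. After Young's inequality we obtain
\begin{equation}\label{energy}
E_m'+C^{-1}Y^2\le CV+C\sum_P\|P\|_\rho^2 .
\end{equation}
The sum is finite. Each $P$ is a product of factors $\partial^j\phi_y$, $\partial^j\sigma_y$ and at most one factor $\partial^ju_y$, with the orders $j$ adding up to at most $m-1$.

Suppose that $P$ contains no factor $\partial^j\sigma_y$. We apply \eqref{prod} with $(g_i,n_i)=(\phi_y,m)$ and $(u,m+1)$. Then $\theta<1$, since
\[
\frac{m-1-j}m+\frac{j+1}{m+1}<1 .
\]
Suppose instead that $P$ contains such a factor. We apply \eqref{prod} with $n_i=m-1$ to the functions $\phi_y$, $\nu^{-\delta}\sigma_y$ and $\nu^{\delta/2}u_y$. These are $\lesssim1$ by \eqref{boot}. Their derivatives of order $m-1$ are $\lesssim Y$ in $\|\cdot\|_\rho$, by Step~1 and $\kappa^{1/2}\le C\nu^\delta$. Hence $\|P\|_\rho\lesssim\nu^{\delta/2}Y$ in this case.

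In both cases we can absorb the $Y$-dependent part of $\|P\|_\rho^2$ into the left-hand side of \eqref{energy}. This leaves $E_m'\lesssim V$. With \eqref{init} and $t\le t_*/\nu$, we get $E_m\lesssim\nu^{-2}$ for every $m$. We now apply
\[
\|\partial^jg\|_{L^\infty}\le C\|g\|_{L^\infty}^{1-\theta}\|\partial^mg\|_{L^2}^\theta,\qquad\theta=\frac j{m-1/2},
\]
to $u$ and $w=u-h$. Since $m$ is arbitrary, $|\partial^ju|+|\partial^jw|\lesssim1$ for every $j$.

\emph{Step 3: the Poisson equation.} Evaluating \eqref{poi} at the extrema of $\sigma$ gives $|\sigma|\lesssim\kappa$. Suppose that $|\partial^i\sigma|\lesssim\kappa$ for $i<j$. Differentiating \eqref{poi} $j$ times, we find
\[
e^\sigma\partial^j\sigma-\kappa\rho\,\partial^{j+2}\sigma=\kappa\big(b_1\partial^{j+1}\sigma+b_2\partial^j\sigma+b_3\big),\qquad|b_1|+|b_2|+|b_3|\lesssim1 .
\]
At a maximum point of $|\partial^j\sigma|$, we have $\partial^{j+1}\sigma=0$ and $\partial^j\sigma\,\partial^{j+2}\sigma\le0$. For small $\gamma$ and $\nu$, we also have $\kappa|b_2|\le\frac12e^\sigma$. Therefore $|\partial^j\sigma|\lesssim\kappa$, and the proposition follows by induction. \qed

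\end{document}
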